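\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Hn}[1]{\|#1\|_{H^1}}
\newcommand{\Dom}{\operatorname{Dom}}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Quantized collapsing tubes]{Existence and quantization of collapsing-tube blow-up for the energy-supercritical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

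\begin{abstract}
We study cylindrically symmetric solutions of $u_t=\Delta u+u^3$, $n\ge5$, in which a four-dimensional bubble of scale $\la(t)$ concentrates along a collapsing $(n-4)$-sphere. For every integer $\ell\ge0$ we construct such a solution with
\[
\la(t)\sim\kappa_*\frac{(T-t)^{\ell+1}}{|\log(T-t)|^{1+\theta_\ell}} .
\]
The exponents $\theta_\ell$ are explicit, and $\theta_0$ is $4/5$ of the Gaussian entropy of the sphere. Conversely, every collapsing tube obeys one of these laws unless $\la$ vanishes to infinite order, and every collapsing tube changes sign. This extends a recent theorem of del Pino, Musso, Wei and Zhou and corrects its logarithmic exponent. We also answer their question on bubbles of other dimensions $k$: finite-time collapsing tubes exist if and only if $k\in\{3,4,5\}$.
\end{abstract}
\maketitle

\section{Introduction}

A solution of $u_t=\Delta u+|u|^{p-1}u$ in dimension $n$ has a type II singularity at time $T$ when $(T-t)^{\frac1{p-1}}\|u(t)\|_\infty$ is unbounded. For $p=\frac{n+2}{n-2}$, Filippas, Herrero and Vel\'azquez \cite{FHV} found such singularities formally in dimensions three to six, with discrete families of rates. Rigorous constructions are given in \cite{Sch,LSW,3D,5D,Ha5,Ha6}, and rigidity results in higher dimensions in \cite{CMR17,WW,JK}.

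For supercritical $p$, radial type II blow-up exists above the Joseph--Lundgren exponent \cite{HV} and is excluded, under mild assumptions, below it \cite{MM}. Nonradial mechanisms were found in \cite{DMW}, where the singular set is a fixed circle, and in \cite{CMR20}, where it is a point.

The work closest to ours is that of del Pino, Musso, Wei and Zhou \cite{DMWZ}, preceded by their preprint with Lai \cite{DLMWZ}. For $p=3$ and $n\ge5$ they introduced the following scenario: the Aubin--Talenti bubble of $\R^4$, at a scale $\la(t)\ll\sqrt{T-t}$, is placed across an $(n-4)$-sphere of radius $\sqrt{2(n-4)(T-t)}$. Theorem 1.1 of \cite{DMWZ} asserts that such a solution exists with
\begin{equation}\label{old}
\la(t)\sim\kappa_*(T-t)|\log(T-t)|^{-\frac n{n-2}} .
\end{equation}
Section 1.3 there asks for the analogue with bubbles of other dimensions. We determine all rates of finite order in the cubic case, and all bubble dimensions for which the scenario occurs.

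\subsection{Quantized type II singularities along a shrinking tube}

Let $3\le k<n$ and
\[
d=n-k,\qquad m=\tfrac{k-2}2,\qquad p=\tfrac{k+2}{k-2},\qquad f(u)=|u|^{p-1}u .
\]
The cubic equation corresponds to $k=4$. Write $x=(x',z)\in\R^{d+1}\times\R^{k-1}$ and $r=|x'|$. \emph{Symmetric} means radial in $x'$ and even in each $z_j$. Let $\Omega$ be $\R^n$ or a smooth bounded symmetric domain containing $0$, and consider
\begin{equation}\label{eqn}
u_t=\Delta u+f(u)\quad\text{in }\Omega\times(0,T).
\end{equation}
On $\R^k$ put $U(X)=\alpha(1+|X|^2)^{-m}$ with $\alpha=(k(k-2))^{m/2}$, and $U_\la=\la^{-m}U(\cdot/\la)$. Let
\[
\mathcal T(t)=\big\{x:\ |(r-\sqrt{2d(T-t)},z)|<\sqrt{T-t}\big\}.
\]

\begin{definition}\label{def}
Let $u$ be a symmetric classical solution of \eqref{eqn}, bounded on $\partial\Omega\times(0,T)$ and on $\Omega\times(0,T')$ for each $T'<T$. We call $u$ a \emph{collapsing tube} if there are $0<\la(t)=o(\sqrt{T-t})$ and $\xi(t)=(1+o(1))\sqrt{2d(T-t)}$ such that, as $t\nearrow T$,
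\[
\int_{\mathcal T(t)}|u-U_{\la}(r-\xi,z)|^{p+1}\,dr\,dz\to0,\qquad
(T-t)^{\frac1{p-1}}\sup_{\Omega\setminus\mathcal T(t)}|u|\to0 .
\]
\end{definition}

Both conditions are scale invariant, and no rate of convergence is assumed. With $L_i^{(s)}$ the Laguerre polynomials, define
\begin{equation}\label{consts}
\Theta_d=|\mathbb S^d|\Big(\frac d{2\pi e}\Big)^{d/2},\qquad
\pi_\ell=\sum_{i+j=\ell}\frac{L_i^{(\frac{d-1}2)}(d/2)^2}{L_i^{(\frac{d-1}2)}(0)}\,L_j^{(\frac{k-3}2)}(0)>0 .
\end{equation}
The number $\Theta_d$ is the Gaussian entropy of $\mathbb S^d$, and $\Theta_d>\sqrt2$ \cite{St}. For $k=4$ set
\[
\theta_\ell=\frac{4\,\Theta_{n-4}\,\pi_\ell}{(2\ell+1)(4\ell+5)},\qquad\text{so that}\quad\theta_0=\frac45\,\Theta_{n-4}.
\]

\begin{theorem}\label{thm1}
Let $k=4$, $n\ge5$ and $\ell\in\{0,1,2,\dots\}$. For every small $T>0$ there is $u_0\in C_c^\infty(\Omega)$ such that the solution of \eqref{eqn} with initial value $u_0$ and zero boundary values is a collapsing tube with
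\begin{equation}\label{law}
\la(t)=(\kappa_*+o(1))\frac{(T-t)^{\ell+1}}{|\log(T-t)|^{1+\theta_\ell}}\quad\text{for some }\kappa_*>0 .
\end{equation}
Moreover,
\begin{equation}\label{profile}
\|u(t)-U_\la(r-\xi,z)\|_{L^\infty(\Omega)}=o(\la^{-m}),\qquad
\sup_{t<T}\|u(t)\|_{L^\infty(\Omega\setminus\mathcal T(t))}<\infty .
\end{equation}
In particular the blow-up is of type II and takes place only at the origin.
\end{theorem}

\begin{theorem}\label{thm2}
Let $k=4$, $n\ge5$, and let $u$ be any collapsing tube. Then either \eqref{law} holds for some $\ell\ge0$, or $\la(t)=O((T-t)^j)$ for every $j$. In both cases $u$ takes negative values in every neighborhood of $(0,T)$.
\end{theorem}

We have $1+\theta_0>2>\frac n{n-2}$. For $n=5$, for example, $1+\theta_0=1+\frac45\sqrt{2\pi/e}\approx2.216$. Hence no collapsing tube has the rate \eqref{old}, or the rate $(T-t)|\log(T-t)|^{-2}$ stated in \cite{DLMWZ}. Also, no collapsing tube is positive, contrary to the abstract of \cite{DMWZ}. The ansatz of that paper is of the kind described in Definition \ref{def}, so the results do conflict. In \cite[Section 7.2]{DMWZ} it is noted that the radial part of the drift error is as large as the leading error, but the resulting change of the correction is not carried out. That term does affect the exponent, as we explain next. Our proofs use no result from \cite{DMWZ,DLMWZ}.

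\subsection{Main difficulties and new ingredients}

\noindent(1) \emph{The scaling law.} Let $k=4$, $\tau=-\log(T-t)$, $\ep=\la/\sqrt{T-t}$ and $c_U=\int U^3$. We reduce the dynamics to two differential equations, for $S\approx16\pi^2\ep|\log\ep|$ and for one Hermite coefficient $\psi$ of the rescaled solution:
\[
S'\approx\tfrac34S-c_U\psi,\qquad
\psi'\approx-(\ell+\tfrac12)\psi-\frac{\Theta_d}{16\pi^2}\,c_U\pi_\ell\,\ep .
\]
The entropy enters through the Gaussian mass of the tube. The coefficient $\frac34$ contains the drift term just mentioned. For a point bubble in $\R^4$ this coefficient is $\frac12$, while $\Theta_d$ and $\pi_\ell$ become $1$ and $\ell+1$. The same system then returns the logarithmic exponents $\frac{2\ell+2}{2\ell+1}$ of \cite{FHV}.

\smallskip
\noindent(2) \emph{Estimates valid for all tubes.} In place of a gluing scheme, we use the Giga--Kohn energy \cite{GK} to show that a very weak norm of the rescaled solution controls its distance to the bubble in $H^1$. The key inequality \eqref{loj} is of \L ojasiewicz type; compare \cite{MRS,RWW}.

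\smallskip
\noindent(3) \emph{Backgrounds vanishing on the sphere.} The dominant Hermite mode may vanish on the sphere, and then it does not determine $\la$. We subtract such modes one order at a time.

\smallskip
Several tools are borrowed. The spectral view of type II rates goes back to \cite{HV,FHV}. Its combination with modulation and a topological argument follows \cite{Sch,HR,CMR20}. The dominant-mode alternative is in the spirit of \cite{FK,MZ}, and we implement it with a version in time of the envelopes of \cite{Tao}.

\subsection{Other transverse dimensions and open questions}

\begin{theorem}\label{thm3}
Let $3\le k<n$. Collapsing tubes exist if and only if $k\le5$. For $k=3$ and $k=5$, Theorem \ref{thm1} holds for every $\ell\ge0$ with \eqref{law} replaced by
\[
\la(t)=(\kappa_*+o(1))(T-t)^{1+2\beta_\ell}\quad(k=3),\qquad
\la(t)=(\kappa_*+o(1))(T-t)^{2\ell+2}\quad(k=5).
\]
Here $\beta_\ell\in(\ell,\ell+1)$ depends only on $n$ and $\ell$, and is defined in Lemma \ref{lem-point}.
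\end{theorem}

This proves the finite-time range of $k$, and the rate $(T-t)^2$ for $k=5$, conjectured in \cite[Section 1.3]{DMWZ}. For $k=3$ our rates are faster than the rate $T-t$ proposed there.

We do not know whether the infinite-order alternative of Theorem \ref{thm2} occurs, and we do not classify the rates for $k=3,5$. Infinite-time concentration lies outside Definition \ref{def}, and so do bubbles on a type I background as in \cite{Ha6}.

Section \ref{s2} introduces the approximate solution. Sections \ref{s3} and \ref{s4} treat the outer and inner problems, and Section \ref{s5} couples them. Section \ref{s6} derives the scaling law and excludes $k\ge6$. The solutions are constructed in Section \ref{s7} and classified in Section \ref{s8}.

\section{The approximate solution and its error}\label{s2}

\subsection{Similarity variables}
Fix a radial cut-off $\chi_0\in C_c^\infty(\Omega)$ equal to $1$ near $0$, and put
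\[
y=\frac x{\sqrt{T-t}},\qquad\tau=-\log(T-t),\qquad\bar w=(T-t)^{m/2}u,\qquad w=\chi_0(x)\bar w .
\]
Then, on $\R^n$,
\begin{equation}\label{w}
w_\tau=F(w)+R,\qquad F(w)=-Aw+f(w),\qquad A=-\Delta+\tfrac12y\cdot\nabla+\tfrac m2 .
\end{equation}
For $y=(y',y'')$ let $X=(|y'|-\sqrt{2d},y'')\in\R^k$, $\Sigma=\{X=0\}$ and $\cN=\{|X|<1\}$. The cut-off error $R$ is supported in $|y|\ge ce^{\tau/2}$. As long as $|\bar w|\le1$ outside $\cN$, interior gradient estimates show that its Gaussian $L^2$ norm is $O(\exp(-ce^\tau))$. This holds up to the initial time if $u_0$ vanishes near $\operatorname{supp}\nabla\chi_0$. In Section \ref{s8} we shall also use \eqref{w} with other functions $R$.

Let $\ip\cdot\cdot$ and $\|\cdot\|$ refer to the space of symmetric functions in $L^2(\gamma)$, where $d\gamma=(4\pi)^{-n/2}e^{-|y|^2/4}dy$, and put $\Hn v^2=\ip{Av}v$. The eigenvalues of $A$ are $\ell+\frac m2$, $\ell\ge0$. If $H_\ell$ denotes the eigenspace, then $H_0\oplus\dots\oplus H_\ell$ is the space of symmetric polynomials of degree at most $2\ell$. Define $\cK_\ell\in H_\ell$ by $\ip h{\cK_\ell}=h(\Sigma)$ for $h\in H_\ell$. It is radial in $y''$. The normalized radial eigenfunctions on $\R^j$ are $L_i^{(j/2-1)}(|y|^2/4)/L_i^{(j/2-1)}(0)^{1/2}$, so
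\[
\cK_\ell(\Sigma)=\|\cK_\ell\|^2=\pi_\ell .
\]
On symmetric functions, $d\gamma=\omega(X)\,dX$ and $-A=\Delta_X+B\cdot\nabla_X-\frac m2$, where
\begin{equation}\label{omega}
\omega_0:=\omega(0)=(4\pi)^{-k/2}\Theta_d,\qquad
B=\nabla\log\omega=-\big(X_1,\tfrac12X_2,\dots,\tfrac12X_k\big)+O(X_1^2).
\end{equation}
We have $\omega\asymp1$ on $\{|X|<\frac54\}$, so the Sobolev and Hardy inequalities of $\R^k$ apply there.

\smallskip
\noindent\textbf{Notation.} We write $(g,h)=\int_{\cN}gh\,dX$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $\tau$.

\subsection{The bubble}
Let $\chi$ be a radial cut-off on $\R^k$, equal to $1$ for $|X|\le\frac18$ and supported in $|X|\le\frac14$. For small $\ep>0$ and $|\zeta|$ put $\tilde X=X-\zeta e_1$ and
\[
Q=Q_{\ep,\zeta}=(\chi U_\ep)(\tilde X),\quad a=\ep^m,\quad Z=\partial_aQ,\quad\sigma=\|Q\|,\quad\Lambda=|\log\ep|,\quad\rho=\ep+|\tilde X| .
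\]
Explicitly, $Z=\alpha\chi(\tilde X)(|\tilde X|^2-\ep^2)(|\tilde X|^2+\ep^2)^{-m-1}$. Thus
\begin{equation}\label{Zb}
|Z|\le Q/a\lesssim\rho^{2-k},\qquad |\nabla Q|/a+|\nabla Z|+|\partial_\ep Z|\lesssim\rho^{1-k}.
\end{equation}
We have $\sigma\asymp\ep^{1/2}$, $\ep\Lambda^{1/2}$, $\ep$ for $k=3$, $k=4$, $k\ge5$ respectively. In particular $a=o(\sigma)$ if $k\ge4$. Define a function $S$ of $\ep$ by
\[
S=a\quad(k=3),\qquad S=\int_0^a(Z,Z)\,da\quad(k=4,5),\qquad S=-\int_a^1(Z,Z)\,da\quad(k\ge6).
\]
For $k=4$, both $(Z,Z)$ and $(Q,Z)/a$ equal $16\pi^2\Lambda+O(1)$. For $k\ge5$, scaling gives $(Z,Z)=c_1\ep^{4-k}+O(1)$ and $(Q,Z)/a=c_2\ep^{4-k}+O(1)$, with $c_1>0$ and $c_2=m^{-1}\int U^2$. Hence
\begin{equation}\label{S}
\begin{aligned}
&S=16\pi^2\ep\Lambda+O(\ep)\quad(k=4),&&S=3c_1\ep^{1/2}+O(a)\quad(k=5),\\
&{-S}\asymp\Lambda\quad(k=6),&&{-S}\asymp\ep^{2-m}\quad(k\ge7).
\end{aligned}
\end{equation}
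The Giga--Kohn energy and its value at the concentrated tube are
\[
E(w)=\tfrac12\ip{Aw}w-\tfrac1{p+1}\int|w|^{p+1}d\gamma,\qquad E_\infty=\frac{\omega_0}k\int_{\R^k}U^{p+1}.
\]

\begin{lemma}\label{lem-Q}
As $\ep+|\zeta|\to0$ the following hold.
\begin{enumerate}
\item[(i)] $\|F(Q)\|\lesssim\sigma+|\zeta|$ and $\|\rho F(Q)\|\lesssim\sigma$. If $k\ge4$, then $\|\rho F(Q)\|=o(\sigma)$.
\item[(ii)] If $k\ge4$, then $(F(Q),Z)\asymp\sigma^2/a$. If $k=4,5$, then
\[
(F(Q),Z)=\kappa S+O\big(a+(\ep^{1/2}+|\zeta|)S\big)
\]
for a constant $\kappa>0$. For $k=4$, $\kappa=\frac34$.
\item[(iii)] If $k\ge4$, then $E_\infty-E(Q)\asymp\zeta^2+\sigma^2$. If $k=3$, the same is true of $E_\infty-E(Q)+Ca^2$ for some constant $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the support of $Q$ we have $F(Q)=B\cdot\nabla Q-\frac m2Q+O(a)$. So $|F(Q)|\lesssim a\rho^{2-k}+a|\zeta|\rho^{1-k}$, which gives (i).

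Expand $B$ at $\zeta e_1$. The term $B(\zeta e_1)\cdot\nabla Q$ is odd in $\tilde X$. By \eqref{omega}, the main linear term has spherical average $-\frac{k+1}{2k}\tilde X\cdot\nabla Q$. Also $\tilde X\cdot\nabla Q=-m(Q+aZ)+O(a)$. Therefore
\begin{equation}\label{FQZ}
(F(Q),Z)=\frac m{2k}\big[(k+1)a(Z,Z)+(Q,Z)\big]+O\Big(a\int_\cN(|\zeta|+\rho)\rho^{4-2k}dX\Big).
\end{equation}
Together with \eqref{S} this proves (ii).

Since $\omega=\omega(\zeta e_1)+O(\rho)$, formula \eqref{FQZ} also holds for $\omega_0^{-1}\ip{F(Q)}Z=-\omega_0^{-1}\partial_aE(Q)$. For $k=3$ its right side is $O(a)$. As $a\to0$, $E(Q)$ tends to $E_\infty\omega(\zeta e_1)/\omega_0=E_\infty(1-\frac12\zeta^2+O(\zeta^3))$. Integration in $a$ gives (iii).
\end{proof}

\subsection{Decomposition of the solution}
Let $L_0=\Delta+pU^{p-1}$ on $\R^k$. We use two standard facts; see \cite{Rey,CMR17}. The bounded solutions of $L_0\phi=0$ are spanned by $Z_0=mU+X\cdot\nabla U$ and $Z_i=\partial_iU$, $1\le i\le k$. The operator $L_0$ has exactly one positive eigenvalue, which is simple, and its eigenfunction $Y>0$ is radial and decays exponentially.

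Let $w$ be symmetric and close in $L^{p+1}(\cN)$ to a bubble with small parameters. By the implicit function theorem, there are unique nearby parameters such that
\begin{equation}\label{orth}
w=Q_{\ep,\zeta}+v,\qquad\big(v,(\chi Z_i)(\tilde X/\ep)\big)=0\quad(0\le i\le k).
\end{equation}
The conditions with $i\ge2$ hold by symmetry. With $Y^\ep=\ep^{-k/2}\chi(\tilde X)Y(\tilde X/\ep)$, define
\begin{gather*}
\delta=\ep+|\zeta|+\|v\|_{L^{p+1}(\cN)}+\|v\|_{L^\infty(\cN^c)},\qquad\cM=\Hn v+\sigma+|\zeta|,\\
\fe=\ep^{-1}(v,Y^\ep)=O(\delta),\qquad D=\|F(w)\|,\qquad J=E(w)-E_\infty .
\end{gather*}
From now on $\delta$ is small. For a collapsing tube, $\delta\to0$ and $\la=(1+o(1))\ep\sqrt{T-t}$.

Multiply the conditions \eqref{orth} by $\ep^{-k/2}$ and differentiate in $\tau$. The matrix multiplying $(\ep_\tau,\zeta_\tau)$ is a fixed invertible diagonal matrix plus $O(\delta)$. Hence
\begin{equation}\label{mod}
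|\ep_\tau|+|\zeta_\tau|\lesssim\|w_\tau\|,\qquad\text{and then}\qquad\ep|\fe_\tau|\lesssim\|w_\tau\| .
\end{equation}

Let $q=16$ if $k\le4$ and $q=\frac{2k}{k-4}$ if $k\ge5$. We write $\|v\|_q$ for the norm of $L^q(\{|X|<\frac12\})$. The nonlinear term $N=f(Q+v)-f(Q)-f'(Q)v$ satisfies
\begin{equation}\label{N}
(|N|,|Z|)\lesssim\|v\|_q^2\quad(k\le5),\qquad(|N|,|Z|)\lesssim\ep^{2-m}\Lambda\|v\|_q^2\quad(k\ge6).
\end{equation}
Indeed, $|N|\lesssim Q^{p-2}v^2$ where $Q>0$, with an additional term $|v|^p$ when $k\le5$. The function $Q^{p-2}|Z|\lesssim\ep^{2-m}\rho^{-4}$ has norm $O(\ep^{m-2k/q}\Lambda)$ in $L^{(q/2)'}$. For $k\le5$ we have $m>2k/q$. The same inequality shows that $Z$ is bounded in $L^s$ for $\frac1s=\frac3{p+1}-\frac2q$, so that $(|v|^p,|Z|)\lesssim\delta^{p-2}\|v\|_q^2$.

\section{The outer problem}\label{s3}

In this section $k\le5$. For $k=4,5$ put $\cA=A$. For $k=3$ the bubble acts on the outer region as a point interaction in the sense of \cite{AGHH}, which we now define. In this case the functions in $\Dom A$ are $C^{1/2}$ near $\Sigma$. Let $\Gamma=\alpha\chi(X)/|X|$, and let $\Gamma_1=O(|X|^{-1})$ be $A\Gamma$ computed away from $\Sigma$. Set
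\[
\Dom\cA=\{\phi+c\Gamma:\ \phi\in\Dom A,\ \phi(\Sigma)=0,\ c\in\R\},\qquad\cA(\phi+c\Gamma)=A\phi+c\Gamma_1 .
\]

\begin{lemma}\label{lem-point}
Let $k=3$. Then $\cA$ is self-adjoint and bounded below, with compact resolvent. For each $\ell\ge0$ it has exactly one eigenvalue $\frac14+\beta_\ell$ with $\ell<\beta_\ell<\ell+1$. This eigenvalue is simple and has an eigenfunction $\Gamma+\Phi_0$ with $\Phi_0\in\Dom A$.
\end{lemma}

\begin{proof}
For $\phi\in\Dom A$, Green's formula gives $\ip{A\phi}\Gamma=\ip\phi{\Gamma_1}+c_\Gamma\phi(\Sigma)$ with $c_\Gamma=4\pi\alpha\omega_0$. The restriction of $A$ to $\{\phi(\Sigma)=0\}$ is closed and densely defined, with deficiency indices $(1,1)$. The operator $\cA$ is a symmetric extension of it by one dimension. So $\cA$ is self-adjoint and bounded below, and its resolvent differs from that of $A$ by a rank one operator.

If $\mu\notin\operatorname{spec}A$, an eigenfunction must be a multiple of $\Gamma+\phi_\mu$, where $\phi_\mu=(A-\mu)^{-1}(\mu\Gamma-\Gamma_1)$. This function is an eigenfunction exactly when $\phi_\mu(\Sigma)=0$. Green's formula gives $\Gamma+\phi_\mu=c_\Gamma\sum_j(j+\frac14-\mu)^{-1}\cK_j$. Since $\partial_\mu\phi_\mu=(A-\mu)^{-1}(\Gamma+\phi_\mu)$, we get
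\[
\partial_\mu\phi_\mu(\Sigma)=c_\Gamma\sum_j\frac{\pi_j}{(j+\frac14-\mu)^2}.
\]
Thus $\phi_\mu(\Sigma)$ increases from $-\infty$ to $\infty$ between consecutive eigenvalues of $A$.
\end{proof}

Fix $C_0$ with $\cA+C_0\ge1$. Our weak norm is $|g|_*=\|(\cA+C_0)^{-n}g\|$, the norm of the dual of $\Dom\cA^n$. For $k=4,5$ we have $\Dom A^n\subset C^1(\overline\cN)$. So the evaluation $\delta_\Sigma:\phi\mapsto\phi(\Sigma)$ has finite weak norm, and $|g|_*\lesssim\|g\|_{L^1(\cN)}+\|g1_{\cN^c}\|$. In all three cases $|Q|_*\lesssim a$.

The embedding $H^1(\gamma)\subset L^2(\gamma)$ is compact, and $\Gamma\notin H^1$. Arguing by contradiction, we obtain for each $\eta>0$
\begin{equation}\label{ehr}
\|g\|\le\eta\Hn g+C_\eta|g|_*,\qquad\text{and for }k=3,\quad|c|\le\eta\Hn g+C_\eta|c\Gamma+g|_* .
\end{equation}
For $k=3$ we have $\|Q-a\Gamma\|\lesssim\delta^{1/2}a$ (see the next proof), and for $k\ge4$ we have $a=o(\sigma)$. Hence, if $\delta$ is small depending on $\eta$,
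\begin{equation}\label{ehr2}
a+\|v\|\le\eta\cM+C_\eta|w|_* .
\end{equation}

\begin{prop}\label{prop-out}
Let $w$ solve \eqref{w}, and put $c_U=\int_{\R^k}U^p$. Then
\begin{align*}
|w_\tau+Aw-\omega_0c_Ua\,\delta_\Sigma|_*&\lesssim\delta\cM+\|R\|&&(k=4,5),\\
|w_\tau+\cA w|_*&\lesssim\delta^{1/2}(D+\cM)+\|v\|_q^2+\|R\|&&(k=3).
\end{align*}
\end{prop}

\begin{proof}
Since $\|Q^{p-1}\|_{L^{2k/(k+2)}}\lesssim a$, we have
\[
\|f(w)-f(Q)\|_{L^1(\cN)}+\|f(w)1_{\cN^c}\|\lesssim(a+\delta)\cM .
\]
For $\phi$ bounded in $C^{0,s}(\cN)$, $0<s\le1$, we have $\ip{f(Q)}\phi=\omega_0c_Ua\phi(\Sigma)+O(a\delta^s)$. This proves the first estimate. It also proves the second when tested against $\phi\in\Dom A$ with $\phi(\Sigma)=0$.

It remains to bound $\ip{F(w)}\Gamma+\ip w{\Gamma_1}$ for $k=3$. Write $F(Q)=F_1+B(\zeta e_1)\cdot\nabla Q$. The four functions
\[
Q/a-\Gamma,\qquad Z-\Gamma,\qquad F_1/a+\Gamma_1,\qquad\partial_aF_1+\Gamma_1
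\]
are $O(|X|^{-1}+\rho^{-1})$ for $|X|\le4\delta$ and $O(\delta|X|^{-2})$ elsewhere. So they are $O(\delta^{1/2})$ in $L^2$. It follows that
\[
\ip{F(w)}\Gamma=\ip{F(Q)}Z+\ip v{\partial_aF(Q)}+\ip NZ+O(\delta^{1/2}D).
\]
The term $B(\zeta e_1)\cdot\nabla Q$ contributes $O(|\zeta|a)$ to the first pairing by oddness, and $O(|\zeta|\Hn v)$ to the second by Hardy's inequality. The term $F_1$ contributes $-\ip{a\Gamma+v}{\Gamma_1}+O(\delta^{1/2}\cM)=-\ip w{\Gamma_1}+O(\delta^{1/2}\cM)$. Now apply \eqref{N}.
\end{proof}

Let $\mu>0$ be an eigenvalue of $\cA$, and let $\Pi^<,\Pi,\Pi^>$ be the spectral projections below, at and above $\mu$. Fix $0\le\nu_-<\mu<\nu_+$ so that $[\nu_-,\nu_+]$ contains no other eigenvalue. Let $I=[\tau_0,\tau_1]$, or $I=[\tau_0,\infty)$ if $\tau_1=\infty$. A positive function $b$ on $I$ is a \emph{weight} if $e^{\nu_-\tau}b$ is nonincreasing and $e^{\nu_+\tau}b$ is nondecreasing.

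\begin{lemma}\label{lem-duh}
Let $b$ be a weight. Assume that $|w|_*\lesssim b$, that $\Pi^<w(\tau_1)=0$ if $\tau_1<\infty$, and that
\[
\int_{I\cap[\tau,\tau+1]}|w_\tau+\cA w|_*\lesssim\tau^{-1/4}b(\tau).
\]
Then $|\Pi^<w|_*\lesssim\tau^{-1/4}b$. The same bound holds for $\Pi^>w$ if it holds at $\tau_0$. If $\tau_1=\infty$ and the integral is only $o(b)$, then $|w-\Pi w|_*=o(b)$.
\end{lemma}

\begin{proof}
Use Duhamel's formula forward from $\tau_0$ for $\Pi^>w$, and backward from $\tau_1$ for $\Pi^<w$. In both cases the norm of the propagator from $s$ to $\tau$ is at most $e^{-c|\tau-s|}b(\tau)/b(s)$ for some $c>0$.
\end{proof}

\section{The inner problem}\label{s4}

Let $\phi$ be compactly supported in $\R^k$, and let $\frac1s=\frac1q+\frac2k$, so that $1<s\le2$. Then
\begin{gather}
\|\phi\|_{L^q}\lesssim\|L_0\phi\|_{L^s}\qquad\text{if }\textstyle\int\phi\chi Z_i=0\text{ for }0\le i\le k,\label{Lq}\\
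\int pU^{p-1}\phi^2\le(1-c)\int|\nabla\phi|^2+C\Big(\int\phi Y\Big)^2+C\sum_i\Big(\int\phi\chi Z_i\Big)^2 .\label{coer}
\end{gather}
For \eqref{Lq}, note that $\phi\mapsto(-\Delta)^{-1}(pU^{p-1}\phi)$ is compact on $L^q$. Its fixed points are bounded, hence are combinations of the $Z_i$. The estimate follows from the Fredholm alternative and the Hardy--Littlewood--Sobolev inequality. For \eqref{coer}, the form of $-L_0$ is nonnegative on $\{\int\phi Y=0\}\subset\dot H^1$ and vanishes there only on the span of the $Z_i$, while its potential part is compact.

In the next proposition time is frozen, and $o(1)$ refers to $\delta\to0$.

\begin{prop}\label{prop-in}
For every $k\ge3$,
\begin{equation}\label{vq}
\|v\|_q\lesssim D+\cM,\qquad c\Hn v^2\le J+o(1).
\end{equation}
If $k\ge4$, then
\begin{equation}\label{loj0}
J+c\cM^2\le CD^2 .
\end{equation}
If $k\le5$, $\eta>0$ and $\delta$ is small depending on $\eta$, then
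\begin{gather}
J+c\cM^2\le\eta D^2+C_\eta|w|_*^2,\label{loj}\\
c\cM^2\le J+C\big(\fe^2+\zeta^2+|w|_*^2+\min\{\sigma,\|w\|\}^2\big),\label{low}\\
|\fe|\lesssim\ep(D+\cM)+\cM^2 .\label{e}
\end{gather}
\end{prop}

\begin{proof}
In $\cN$ we have
\begin{equation}\label{veq}
\Delta_Xv+f(Q+v)-f(Q)=F(w)-F(Q)-B\cdot\nabla v+\tfrac m2v .
\end{equation}
The right side is $O(D+\cM)$ in $L^2$. Moreover $f(Q+v)-f(Q)=(pU_\ep^{p-1}(\tilde X)+V)v$ with $\|V\|_{L^{k/2}(\cN)}=o(1)$. Let $\chi_1$ be a cut-off supported in $\cN$ and equal to $1$ for $|X|\le\frac12$. Apply the scale-invariant estimate \eqref{Lq} to $\chi_1v$ and absorb the term containing $V$. This gives the first bound in \eqref{vq}.

Taylor's formula gives
\begin{equation}\label{taylor}
J=E(Q)-E_\infty-\ip{F(Q)}v+\tfrac12\ip{(A-f'(Q))v}v+o(1)\Hn v^2 .
\end{equation}
By Hardy's inequality, $|\ip{F(Q)}v|\lesssim\|\rho F(Q)\|\Hn v$. Since $\ip{f'(Q)v}v\lesssim\delta^2$, the second bound in \eqref{vq} follows.

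Because $q>p+1$, we also have $\ip{f'(Q)v}v=o(1)\|v\|_q^2$. Pairing $F(w)-F(Q)$ with $v$ therefore yields
\[
\Hn v^2\lesssim D\|v\|+\|\rho F(Q)\|^2+o(1)(D+\cM)^2 .
\]
We combine this with \eqref{taylor} and Lemma \ref{lem-Q}(i),(iii) to get
\[
J+c\cM^2\le CD\|v\|+Ca^2+o(1)D^2 .
\]
For $k\ge4$, where $a=o(\cM)$, Young's inequality gives \eqref{loj0}. For $k\le5$, Young's inequality and \eqref{ehr2} give \eqref{loj}.

Next apply \eqref{coer}, rescaled, to $\phi=\chi_1\omega^{1/2}v$. We have $\int|\nabla\phi|^2\le(1+\frac c2)\Hn v^2+C\|v\|^2$. By \eqref{orth}, the linear functionals in \eqref{coer} are $O(|\fe|+\ep\Hn v)$. Thus
\[
\ip{(A-f'(Q))v}v\ge c'\Hn v^2-C\fe^2-C\|v\|^2 .
\]
Insert this in \eqref{taylor}, and use $\sigma\le\|w\|+\|v\|$ and \eqref{ehr2}. This proves \eqref{low}.

Finally pair \eqref{veq} with $Y^\ep$, which is bounded in $L^2$. The linear part of the left side gives a fixed positive multiple of $\fe/\ep$, up to $O(\|v\|)$. Since $p\ge2$ and $\|Y^\ep\|_{L^{p+1}}\lesssim\ep^{-1}$, we have $|(N,Y^\ep)|\lesssim\ep^{-1}\Hn v^2$. This proves \eqref{e}.
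\end{proof}

\section{Estimates for the coupled problem}\label{s5}

\begin{prop}\label{prop-en}
Let $k\le5$, let $b$ be a weight, and let $w$ solve \eqref{w} on $I$. Assume that $\tau_0$ is large and $\sup_I\delta$ is small, depending only on $n$ and $\nu_+$. Assume also that, for some $K$,
\begin{equation}\label{H}
b\le K,\quad|w|_*\le Kb,\quad J(\tau_0)\le Kb(\tau_0)^2,\quad\|R\|+(|R|,|Z|)\le e^{-\tau/4}(\cM+b).
\end{equation}
If $\tau_1=\infty$, assume $\delta\to0$. If $\tau_1<\infty$, assume $\fe=\zeta=0$ and $\sigma\le Kb$ at $\tau_1$. Then on $I$, with constants depending only on $K$, $n$ and $\nu_+$,
\[
\cM\lesssim b,\qquad\int_\tau^{\tau_1}D^2\lesssim b(\tau)^2,\qquad\|w_\tau\|+\|v\|_q\lesssim D+b .
\]
\end{prop}

\begin{proof}
Put $J_-=\max\{-J,0\}$. We have $J'=-D^2-\ip{F(w)}R$, and $\cM^2\lesssim\eta D^2+J_-+C_\eta K^2b^2$ by \eqref{loj}. So
\begin{equation}\label{J}
J'\le-\tfrac14D^2+Ce^{-\tau/2}(J_-+b^2).
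\end{equation}
If $\tau_1<\infty$, then $J_-(\tau_1)\lesssim b(\tau_1)^2$ by \eqref{low}. If $\tau_1=\infty$, then $J_-\to0$ by \eqref{vq}. Since $b$ is nonincreasing, Gronwall's inequality, applied backward, gives $J_-\lesssim b^2$.

Now take $\eta=(8\nu_++4)^{-1}$ in \eqref{loj}. Then \eqref{J} gives $J'\le-(2\nu_++1)J+Cb^2$, hence $J\lesssim b^2$. Integrating \eqref{J} proves the bound on $\int D^2$. By \eqref{loj} and \eqref{vq},
\[
\cM+\|w_\tau\|+\|v\|_q\lesssim D+b .
\]

It remains to bound $\cM$ at every time. Each interval $I\cap[\tau,\tau+1]$ contains a time at which $\cM\lesssim b(\tau)$. If the interval has length one, choose a time with $D\lesssim b(\tau)$. Otherwise choose $\tau_1$ and use \eqref{low}. Integrating $|\zeta_\tau|+\|w_\tau\|$ from that time gives $|\zeta|+\|w\|\lesssim b$ on $I$. So $\cM^2\lesssim\fe^2+b^2$ by \eqref{low}, where the coefficient of $\fe^2$ does not depend on $K$. As $\fe=O(\delta)$, \eqref{e} yields
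\[
|\fe|\le C_1(\ep D+b).
\]
Suppose that $|\fe(\tau)|>2C_1b(\tau)$. Since $\fe$ vanishes at $\tau_1$ or tends to $0$, there is a first $\tau'>\tau$ with $|\fe(\tau')|=2C_1b(\tau)$. On $[\tau,\tau']$ we have $b\le\ep D$ and $|\fe|\lesssim\ep D$, so $|(\fe^2)_\tau|\lesssim D^2$ by \eqref{mod}. Integration gives $\fe(\tau)^2\lesssim b(\tau)^2$.
\end{proof}

Pointwise bounds come from the following standard lemma, in which $B_1$ is the unit ball of $\R^k$.

\begin{lemma}\label{lem-reg}
Let $w$ solve $w_\tau=\Delta_Xw+B\cdot\nabla w+cw+f(w)$ in $B_1\times[0,t]$, with $t\le1$ and bounded $B$, $c$. Suppose that $M=\sup_\tau\|w\|_{L^{p+1}(B_1)}$ is small. Then on $B_{1/2}$ we have $|w(t)|\lesssim M$ if $t=1$, and $|w(t)|\lesssim M+\|w(0)\|_\infty$ if $\|w(0)\|_\infty\le1$.
\end{lemma}

\begin{proof}
The potential $|w|^{p-1}$ is small in $L^\infty_\tau L^{k/2}$. When we test with $\varphi^2|w|^{s-2}w$, where $\varphi$ is a cut-off and $s\le2(p+1)$, it is absorbed by Sobolev's inequality. Finitely many Moser steps bound $w$ locally in $L^\infty_\tau L^{2(p+1)}$. The potential is then bounded in $L^\infty_\tau L^k$, and the local maximum estimate for linear equations \cite[Chapter III]{LSU} applies.
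\end{proof}

Since $\frac m2\ge\frac14$, the function $e^{-\tau/5}$ is a supersolution of $\partial_\tau+A-|\bar w|^{p-1}$ wherever $\bar w$ is small. Also $\bar w=O(e^{-m\tau/2})$ on the rescaled boundary of $\Omega$. So, while $\bar w$ is small outside $\cN$, the maximum principle gives
\begin{equation}\label{max}
|\bar w|\lesssim e^{-\tau/5}\ \text{ outside }\cN,\quad\text{provided this holds on }\partial\cN\text{ and at }\tau_0 .
\end{equation}

\section{The reduced equation for the scale}\label{s6}

Let $k\ge4$, let $h(y,\tau)$ be smooth and symmetric, and put $g=v-h$. By oddness, $(Q_\tau,Z)=S_\tau$. Pairing \eqref{w} with $Z$ gives
\begin{equation}\label{id}
\frac d{d\tau}\big[S+(g,Z)\big]=(F(Q),Z)+(f'(Q)Z,h)-(h_\tau+Ah,Z)+(g,Z^*+Z_\tau)+(N+R,Z),
\end{equation}
where $Z^*=\Delta_XZ+f'(Q)Z-\operatorname{div}(BZ)-\frac m2Z$. Since $\Delta_XZ+f'(Q)Z=O(1)$, \eqref{Zb} and \eqref{mod} give
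\begin{equation}\label{Zs}
|Z^*+Z_\tau|\lesssim\rho^{2-k}+(|\zeta|+\|w_\tau\|)\rho^{1-k}.
\end{equation}

\subsection{The cases $k=4,5$}
Fix $\ell\ge0$, set $\theta_\ell=0$ if $k=5$, and put
\begin{equation}\label{data}
\mu=\ell+\frac m2,\quad\Phi=-\frac{\cK_\ell}{\pi_\ell},\quad\psi=\frac{\ip w\Phi}{\|\Phi\|^2}=-\ip w{\cK_\ell},\quad s_*=\frac{c_U}{\kappa+\mu},\quad b_\ell=e^{-\mu\tau}\tau^{-\theta_\ell}.
\end{equation}
By Proposition \ref{prop-out},
\begin{equation}\label{psi}
\psi'=-\mu\psi-\omega_0c_U\pi_\ell\,a+O(\delta\cM+\|R\|).
\end{equation}

\begin{prop}\label{prop-law}
Let $k=4,5$. In addition to the hypotheses of Proposition \ref{prop-en}, assume
\begin{gather*}
\delta\le Ke^{-\tau/10},\qquad a+|w-\psi\Phi|_*\le K\tau^{-1/4}b,\qquad S\le K\tau b,\\
|\psi|\ge b/K,\qquad|\log b+\mu\tau|\le K\tau^{3/4},
\end{gather*}
and $S=s_*\psi$ at $\tau_1$ if $\tau_1<\infty$. Then there is $\vartheta>0$ such that, for $\tau\in I$ large depending on $K$, we have $\psi>0$ and
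\[
S=s_*\psi\,\big(1+O(\tau^{-\vartheta})\big),\qquad\frac d{d\tau}\log\frac\psi{b_\ell}=O(\tau^{-1-\vartheta}).
\]
\end{prop}

\begin{proof}
Take $h=\psi\Phi$ in \eqref{id}. Then $\Hn g\lesssim b$, $|g|_*\lesssim\tau^{-1/4}b$ and $\|g\|_q\lesssim D+b$. Interpolate first between $H^1$ and the weak norm, and then between $L^2$ and $L^{p+1}$. This gives $\|g\|_{L^3(\cN)}\lesssim\tau^{-\vartheta}b$ for some $\vartheta\in(0,\frac14)$. Now $\rho^{2-k}$ is bounded in $L^{3/2}$ and $\rho^{1-k}$ is bounded in $L^{q'}$. So \eqref{Zs} and \eqref{N} give
\[
|(g,Z)|\lesssim\tau^{-\vartheta}b,\qquad|(g,Z^*+Z_\tau)|+|(N+R,Z)|\lesssim\tau^{-\vartheta}b+(D+b)^2 .
\]
By \eqref{psi}, $(h_\tau+Ah,Z)=O(\tau^{-1/4}b)$. Since $\int f'(Q)Z=\partial_a\int Q^p=c_U+O(\ep^2)$ and $\int|X||f'(Q)Z|\lesssim\delta$, we have $(f'(Q)Z,h)=-c_U\psi+O(\delta b)$.

Set $\Xi=S+(g,Z)-s_*\psi$. Lemma \ref{lem-Q}(ii) and the definition of $s_*$ turn \eqref{id} into
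\[
\Xi'=\kappa\Xi+O(\tau^{-\vartheta}b+D^2).
\]
Either $|\Xi(\tau_1)|\lesssim\tau_1^{-\vartheta}b(\tau_1)$, or $\tau_1=\infty$ and $\Xi\to0$. As $\kappa>0$, backward integration gives $|\Xi|\lesssim\tau^{-\vartheta}b$. This proves the formula for $S$, and $\psi>0$ follows.

If $k=5$, then $a\asymp\psi^3$ and \eqref{psi} finishes the proof. If $k=4$, then $\ep\Lambda\asymp b$, so $\Lambda=\mu\tau+O(\tau^{3/4})$. By \eqref{S} and \eqref{psi},
\[
\frac{\psi'}\psi=-\mu-\frac{\omega_0c_U^2\pi_\ell}{16\pi^2\mu(\kappa+\mu)}\,\frac1\tau+O(\tau^{-1-\vartheta}).
\]
Here $c_U=8\sqrt2\pi^2$, $\omega_0=\Theta_d/(16\pi^2)$, $\mu=\ell+\frac12$ and $\kappa=\frac34$. So the coefficient of $-1/\tau$ is $\Theta_d\pi_\ell/\big(2(\ell+\frac12)(\ell+\frac54)\big)=\theta_\ell$.
\end{proof}

\subsection{Nonexistence for $k\ge6$}\label{s62}
Suppose that $u$ is a collapsing tube. We have $J'\le-\frac12D^2+\|R\|^2$, and $J_-\to0$ by \eqref{vq}. Hence $D$ is square integrable and $J_-(\tau)\le\int_\tau^\infty\|R\|^2$. By \eqref{loj0}, $\mathcal D:=D+\cM+\|R\|$ is square integrable near $\infty$.

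Take $h=0$ in \eqref{id}, and let $P=-S-(v,Z)$. The norm of $Z$ in $L^{2k/(k+2)}$ is $O(\Lambda^{2/3})$ for $k=6$ and $O(\ep^{2-m})$ for $k\ge7$. So by \eqref{S},
\[
P=(1+O(\delta))|S|\to\infty .
\]
On the other hand, $\rho^{2-k}\le\ep^{2-m}\rho^{-m-2}$. Since $q'=k/(m+3)$, the norms of $\rho^{-m-2}$ and $\rho^{-m-3}$ in $L^{q'}$ are $O(1)$ and $O(\Lambda)$. Recall that $R=0$ in $\cN$. Lemma \ref{lem-Q}(ii), \eqref{N}, \eqref{vq} and \eqref{Zs} give
\[
P'\le\ep^{2-m}\big(-c+C\mathcal D+C\Lambda\mathcal D^2\big)\le C\ep^{2-m}\Lambda\mathcal D^2\le C\mathcal D^2P\log P .
\]
Thus $\log\log P$ is bounded above, a contradiction. \qed

\section{Construction of the solutions}\label{s7}

Let $k\le5$ and $\ell\ge0$. For $k=4,5$ we use \eqref{data} and put $\Phi_0=\Phi$. For $k=3$ let $\mu=\frac14+\beta_\ell$ and $\Phi=\Gamma+\Phi_0$ be given by Lemma \ref{lem-point}, and put $\psi=\ip w\Phi/\|\Phi\|^2$, $s_*=1$ and $b_\ell=e^{-\mu\tau}$. Let $\tau_0=-\log T$ be large. Then $b=b_\ell$ is a weight. We write $b_0=b(\tau_0)$. Unless stated otherwise, constants in this section do not depend on $\tau_0$ or $\tau_1$.

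\subsection{The initial data}
Let $\{h_i\}$ be an orthonormal basis of the orthogonal complement of $\Phi$ in the range of $\Pi^<+\Pi$. We choose the following functions.
\begin{itemize}
\item Symmetric $\varphi_i\in C_c^\infty(\R^n\setminus\Sigma)$ with $\ip{\varphi_i}{h_j}=\delta_{ij}$ and $\ip{\varphi_i}\Phi=0$.
\item A radial $\hat Y\in C_c^\infty(\R^k)$ with $\int\hat Y\chi Z_0=0$, $\int\hat YY=1$ and $\int\hat YL_0\hat Y>0$. To obtain it, cut off a suitable $Y-cZ_0$ at a large radius and normalize.
\item A standard symmetric cut-off $\chi_*$, vanishing where $|X|\le\tau_0^{-1/4}$ or $|y|\ge2\tau_0^{1/4}$, and equal to $1$ where $|X|\ge2\tau_0^{-1/4}$ and $|y|\le\tau_0^{1/4}$.
\end{itemize}
Hardy's inequality and the bound $\||y|\Phi_0\|\lesssim\Hn{\Phi_0}$ give $\Hn{\chi_*\Phi_0}\lesssim1$ and $\|(1-\chi_*)\Phi_0\|\lesssim\tau_0^{-1/4}$. Local elliptic estimates give $|\Phi_0|\lesssim e^{|y|^2}$ for $|X|\ge\frac12$.

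We solve \eqref{eqn} with zero boundary values and
\[
\bar w(\tau_0)=Q_{\ep_0,\zeta_0}+b_0\chi_*\Phi_0+\sum_ic_i\varphi_i+e_0\,\ep_0^{-m}\hat Y\Big(\frac{X-\zeta_0e_1}{\ep_0}\Big).
\]
The parameter $\mathfrak p=(c,e_0,\zeta_0,S_0)$, where $S_0=S(\ep_0)$, ranges over
\[
\mathcal P=\big\{|c|<b_0,\quad|e_0|<\tau_0b_0,\quad|\zeta_0|<\tau_0b_0,\quad\tfrac12<S_0/(s_*b_0)<2\big\}.
\]
For $k=3$ we fix $S_0=b_0$ and omit this parameter. The data satisfy \eqref{orth} with parameters $(\ep_0,\zeta_0)$. Uniformly on $\mathcal P$,
\begin{equation}\label{init}
\Big|w(\tau_0)-b_0\Phi-\sum_ic_i\varphi_i\Big|_*\lesssim\tau_0^{-1/4}b_0,\qquad\fe(\tau_0)=e_0+o(b_0),\qquad J(\tau_0)\le Cb_0^2 .
\end{equation}
The last bound follows from \eqref{taylor}, which gives $J(\tau_0)\le Cb_0^2+Cb_0|e_0|-c'e_0^2$ by the choice of $\hat Y$.

\subsection{A priori bounds}
Let $\mathcal O\subset\mathcal P\times[\tau_0,\infty)$ be the set of $(\mathfrak p,\tau_1)$ for which the solution exists on $[\tau_0,\tau_1]$ and satisfies there
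\begin{equation}\label{boot}
\delta+\sup_{\cN^c}|\bar w|<e^{-\tau/10},\qquad|w|_*<Kb,\qquad\frac12<\frac\psi b<2,\qquad\frac12<\frac S{s_*b}<2 .
\end{equation}
This set is relatively open. We fix $K>2|\Phi|_*$ so large that $\mathcal P\times\{\tau_0\}\subset\mathcal O$ for all large $\tau_0$. On $\mathcal O$ define the continuous map
\[
\mathcal F(\mathfrak p,\tau_1)=\big((\ip w{h_i})_i,\ \fe,\ \zeta,\ S-s_*\psi\big)\big|_{\tau=\tau_1},
\]
omitting the last component if $k=3$.

\begin{lemma}\label{lem-boot}
If $\mathcal F(\mathfrak p,\tau_1)=0$, then $|c|\lesssim\tau_0^{-1/4}b_0$ and $|e_0|+|\zeta_0|\lesssim b_0$. Moreover, for $\tau_0\le\tau\le\tau'\le\tau_1$,
\begin{gather*}
\cM+\sup_{\partial\cN}|w|\lesssim b,\qquad\delta+\sup_{\cN^c}|\bar w|\lesssim e^{-\tau/5},\qquad|w-\psi\Phi|_*\lesssim\tau^{-1/4}b,\\
\Big|\frac\psi b(\tau)-\frac\psi b(\tau')\Big|\lesssim\tau^{-\vartheta},\qquad S=(s_*+o(1))\psi,
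\end{gather*}
where $o(1)\to0$ uniformly as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Since $\sigma\lesssim S\lesssim b$, Proposition \ref{prop-en} applies and gives $\cM\lesssim b$. In particular $|e_0|+|\zeta_0|\lesssim b_0$. On the shell $\frac34<|X|<\frac54$ we have $w=v$, so Lemma \ref{lem-reg} gives $|w|\lesssim b$ on $\partial\cN$. Then \eqref{max} gives the bound on $\delta+\sup_{\cN^c}|\bar w|$.

For $k=4,5$, \eqref{boot} implies $a\lesssim b/\tau$. So in all cases Proposition \ref{prop-out} allows us to apply Lemma \ref{lem-duh}, and $|\Pi^<w|_*\lesssim\tau^{-1/4}b$. For $k=4,5$, let $h\in H_\ell$ be orthogonal to $\Phi$. Then $h(\Sigma)=0$, so
\[
\big(e^{\mu\tau}\ip wh\big)'=O(e^{-\tau/5}e^{\mu\tau}b).
\]
Integration from $\tau_1$ gives $\ip wh=O(e^{-\tau/5}b)$. Thus $|\ip w{h_i}|\lesssim\tau^{-1/4}b$ for all $i$.

At $\tau_0$, this and \eqref{init} give the bound on $c$, and then $|\Pi^>w(\tau_0)|_*\lesssim\tau_0^{-1/4}b_0$. Lemma \ref{lem-duh} now proves the bound on $w-\psi\Phi$.

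For $k=4,5$ the last two claims follow from Proposition \ref{prop-law}. For $k=3$, Proposition \ref{prop-out} gives $\int_{I\cap[\tau,\tau+1]}|(\psi/b)'|\lesssim e^{-\tau/10}$. We apply \eqref{ehr} to
\[
(a-\psi)\Gamma+(v-\psi\Phi_0)=(w-\psi\Phi)-(Q-a\Gamma).
\]
This gives $|a-\psi|\le(C\eta+C_\eta\tau^{-1/4})b$ for every $\eta>0$.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm3}}
Fix a large $\tau_0$, and let $\tau_*>\tau_0$. By \eqref{init}, $\psi(\tau_0)/b_0$ is close to $1$. So by Lemma \ref{lem-boot}, the zeros of $\mathcal F$ stay away from $\partial\mathcal P$ and satisfy \eqref{boot} with a uniform margin. For zeros with $\tau_1\le\tau_*$, the scale $\ep$ is bounded below. Lemma \ref{lem-reg}, rescaled to balls of radius much smaller than $\inf\ep$, then bounds these solutions in $L^\infty$ by a constant depending on $\tau_0$ and $\tau_*$. By continuous dependence, the zeros with $\tau_1\le\tau_*$ form a compact subset of $\mathcal O$.

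By \eqref{init},
\[
\mathcal F(\mathfrak p,\tau_0)=(c,e_0,\zeta_0,S_0-s_*b_0)+o(b_0),
\]
which has degree one on $\mathcal P$. By the homotopy invariance of the Brouwer degree, $\mathcal F(\cdot,\tau_*)$ has a zero. Let $\tau_*\to\infty$ and take a limit point of these zeros. By the same compactness argument, the corresponding solution exists for all $\tau\ge\tau_0$ and satisfies the bounds of Proposition \ref{prop-en} and Lemma \ref{lem-boot}.

This solution is a collapsing tube with $\la=e^{-\tau/2}\ep$ and $\xi=e^{-\tau/2}(\sqrt{2d}+\zeta)$, and $S/b_\ell$ has a positive limit. By \eqref{S}, $\ep$ is asymptotic to a positive multiple of $e^{-2\mu\tau}$ for $k=3,5$, and of $e^{-\mu\tau}\tau^{-1-\theta_\ell}$ for $k=4$. These are the stated rates.

It remains to prove \eqref{profile}. On $\partial\mathcal T(t)$ we have $|u|\lesssim e^{m\tau/2}b\lesssim1$. Outside $\mathcal T(t)$ we have $|u|^{p-1}\lesssim(T-t)^{-1+(p-1)/5}$, which is integrable in time. So $u$ is bounded there by the maximum principle.

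By \eqref{mod}, $\ep$ and $\zeta$ vary by $O(\ep b)$ on $[\tau-\ep(\tau)^2,\tau]$. After rescaling by $\ep(\tau)$, the solution is therefore $o(1)$-close to $U$ in $L^{p+1}$ during a unit time. Lemma \ref{lem-reg} on small balls gives uniform bounds, and hence uniform H\"older bounds. So the convergence to $U$ is uniform.

Together with Section \ref{s62}, this proves both theorems. \qed

\section{Classification of the rates}\label{s8}

We prove Theorem \ref{thm2}. Let $k=4$ and let $u$ be a collapsing tube. Constants may now depend on $u$ and $\ell$, and $\tau$ is large. Since $J'\le\|R\|^2$, \eqref{vq} shows that $\Hn w$ is bounded.

\subsection{Backgrounds}
A \emph{background of order $\ell$} is a function
\[
\Psi=\chi_0(e^{-\tau/2}y)\sum_{j=0}^\ell e^{-(j+\frac12)\tau}P_j(y),
\]
where each $P_j$ is a symmetric polynomial of degree at most $2j$, and
\[
P_j(\Sigma)=0,\qquad\big(A-j-\tfrac12\big)P_j=\sum_{j_1+j_2+j_3=j-1}P_{j_1}P_{j_2}P_{j_3}.
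\]
The only background of order $0$ is $\Psi=0$. Every background extends to the next order: the right side lies in $H_0\oplus\dots\oplus H_{j-1}$, where $A-j-\frac12$ is invertible, and we can add a multiple of $\cK_j$ to achieve $P_j(\Sigma)=0$.

We have $|\Psi|\lesssim e^{-\tau/2}\min\{1,|X|\}$. Also $F(\Psi)-\Psi_\tau=O(e^{-(\ell+\frac32)\tau})$, both in $L^2(\gamma)$ and uniformly on $\cN$. The function $\tilde w=w-\Psi$ solves \eqref{w} with $R$ replaced by
\[
\tilde R=R+3\tilde w^2\Psi+3\tilde w\Psi^2+F(\Psi)-\Psi_\tau .
\]
From now on $Q$, $v$, $\ep$, $\delta$, $\cM$ and $\psi$ refer to $\tilde w$. We still have $\delta\to0$, $\cM\lesssim1$ and $\la=(1+o(1))e^{-\tau/2}\ep$. From $Q\lesssim\ep\rho^{-2}$, $|X|\le\rho+|\zeta|$, and the Sobolev and Hardy inequalities, we obtain
\[
\||X|Q^2\|+\big(|X|Q^2+|X|^2Q,|Z|\big)\lesssim\ep+|\zeta|,\qquad\|\tilde w\|+\|v^2\|+(v^2+|v|,|Z|)\lesssim\cM .
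\]
Hence
\begin{equation}\label{Rt}
\|\tilde R\|+(|\tilde R|,|Z|)\lesssim e^{-\tau/2}\big(\cM+e^{-(\ell+1)\tau}\big).
\end{equation}

\subsection{An alternative at each order}
Let $\mu=\ell+\frac12$, $\nu_-=\ell$ and $\nu_+=\ell+1$.

\begin{lemma}\label{lem-alt}
Let $\Psi$ be a background of order $\ell$ with $|\tilde w|_*\lesssim e^{-\ell\tau}$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $|\tilde w|_*+\cM\lesssim e^{-(\ell+1)\tau}$.
\item[(b)] The hypotheses of Proposition \ref{prop-en} hold for $\tilde w$ with a weight $b\asymp|\Pi\tilde w|_*$. Moreover $b=e^{-\mu\tau+o(\tau)}$ and $\delta\lesssim e^{-\tau/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large $\tau_0$ and put
\[
G(s)=|\tilde w(s)|_*+e^{-(\ell+1)s},\qquad\mathtt k(t)=\min\{e^{-\ell t},e^{-(\ell+1)t}\},\qquad b(\tau)=\sup_{s\ge\tau_0}\mathtt k(\tau-s)G(s).
\]
Then $b$ is finite, $b\ge G$, and $b$ is a weight, that is, $b(\tau)\ge\mathtt k(\tau-s)b(s)$. By \eqref{Rt}, Proposition \ref{prop-en} applies, so $\cM\lesssim b$. If $e^{(\ell+1)\tau}b$ is bounded, then (a) holds.

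Otherwise $e^{-(\ell+1)\tau}=o(b)$ by monotonicity. Since $a=o(\cM)$, Proposition \ref{prop-out} gives $|\tilde w_\tau+A\tilde w|_*=o(b)$. With $h=\Pi\tilde w$, this and Lemma \ref{lem-duh} give
\begin{equation}\label{h}
G=|h|_*+o(b),\qquad h_\tau=-\mu h+o(b).
\end{equation}
Given $\tau$, choose $s$ with $b(\tau)\le2\mathtt k(\tau-s)G(s)$. Then $b(s)\le2G(s)$. Also $s\to\infty$ as $\tau\to\infty$, because $e^{(\ell+1)\tau}b\to\infty$. By \eqref{h},
\[
G(s+t)=(e^{-\mu t}+o(1))G(s)\qquad\text{for }|t|\le2 .
\]
If $\pm(\tau-s)\ge2$, this gives
\[
b(\tau)\ge\mathtt k(\tau-s\mp2)\,G(s\pm2)=(e+o(1))\,\mathtt k(\tau-s)G(s),
\]
which contradicts the choice of $s$. So $|\tau-s|<2$, and $b(\tau)\asymp G(\tau)\asymp|h(\tau)|_*$. Now \eqref{h} gives $b=e^{-\mu\tau+o(\tau)}$.

On the shell $\frac34<|X|<\frac54$, the function $w=v+\Psi$ is $O(e^{-\tau/3})$ in $L^4$. Lemma \ref{lem-reg} and \eqref{max} then give $\delta\lesssim e^{-\tau/5}$.
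\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
The hypothesis of Lemma \ref{lem-alt} holds for $\ell=0$. Assume that it holds for some $\ell$.

Suppose first that (b) holds. Write $\Pi\tilde w=\psi\Phi+h^\perp$, so that $h^\perp$ is orthogonal to $\cK_\ell=\Pi\delta_\Sigma$. Proposition \ref{prop-out} gives $(e^{\mu\tau}h^\perp)'=O(e^{-\tau/6})$. Thus
\[
h^\perp=e^{-\mu\tau}\big(h_\infty+O(e^{-\tau/6})\big),\qquad h_\infty\in H_\ell,\quad h_\infty(\Sigma)=0 .
\]
Replace $P_\ell$ by $P_\ell+h_\infty$. The result is again a background of order $\ell$ satisfying the hypothesis of Lemma \ref{lem-alt}, and we apply that lemma once more. We may therefore assume that either (a) holds, or (b) holds with $h^\perp=O(e^{-\tau/7}b)$.

In the second case $|\psi|\asymp b$. From $\ep\Lambda^{1/2}\lesssim b=e^{-\mu\tau+o(\tau)}$ we get $a\lesssim\tau^{-1/2}b$ and $S\lesssim\tau b$. Then Proposition \ref{prop-out} and Lemma \ref{lem-duh} give $|\tilde w-\psi\Phi|_*\lesssim\tau^{-1/4}b$, and \eqref{psi} gives $\log b=-\mu\tau+O(\tau^{1/2})$. So Proposition \ref{prop-law} applies. Hence $\psi>0$ for large $\tau$ and $S/b_\ell$ has a positive limit, which is \eqref{law}.

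In case (a) we have $\ep\lesssim e^{-(\ell+1)\tau}$. Extending $\Psi$ to order $\ell+1$, we obtain the hypothesis of Lemma \ref{lem-alt} for $\ell+1$. By induction, either \eqref{law} holds for some $\ell$, or $\la=O((T-t)^j)$ for every $j$.

Finally, suppose that $u\ge0$ near $(0,T)$. There $u$ is a nonzero supersolution of the heat equation, so $u\ge c>0$ in a smaller neighborhood. Choosing $\chi_0$ with small support, we get $\ip w1\gtrsim e^{-\tau/2}$. At the step $\ell=0$ we have $\tilde w=w$ and $\psi=-\ip w1$. Case (a) gives $\ip w1=O(e^{-\tau})$, and case (b) gives $\ip w1<0$. Both are impossible. \qed

\end{document}
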